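\documentclass[11pt]{amsart}
\usepackage[text={450pt,575pt},centering]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}

\title[Unobstructedness of affine toric varieties]{Unobstructedness of Affine Toric Varieties\\ with Crepant Centres in Codimension Two}
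\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, in every dimension and over every field, which affine canonical toric varieties without crepant centres of codimension at least three are unobstructed. The answer is a linear condition on Minkowski summands. Terminal toric varieties of any index satisfy it, so they are unobstructed in equal and in mixed characteristic. In characteristic zero and dimension at most four, exactly one variety of the class is obstructed.
\end{abstract}

\maketitle

\section{Introduction}

A variety is \emph{unobstructed} if its infinitesimal deformations lift along every surjection of Artinian local rings. When a miniversal base exists, this says that the base is smooth. For a non-isolated affine singularity the tangent space $T^1$ is usually infinite-dimensional, and all of its directions have to be integrated at once.

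For affine toric varieties, Altmann and Sletsj{\o}e computed the tangent and obstruction spaces \cite{AS98}, and Altmann and van Straten found classes in which the obstruction space vanishes \cite{AvS00}. Altmann constructed the versal deformation of an isolated Gorenstein toric singularity \cite{Alt97}. Filip recently described the deformations of any affine toric variety in the multiples of a single degree \cite{Fil26b}. The closest result to ours is due to Filip and Zalar \cite{FZ26}: an affine terminal Gorenstein toric variety over $\CC$ of dimension at most four is unobstructed.

We remove the hypotheses on the dimension, the index and the ground field, and we go beyond terminal singularities. Let $X$ be an affine $\QQ$-Gorenstein toric variety over a field $k$, and let $P$ be the convex hull of the primitive generators of its cone. We call $X$ \emph{skeletal} if it is Gorenstein in codimension two and all lattice points of $P$ lie in its $1$-skeleton. A canonical toric variety is skeletal exactly when all its crepant exceptional divisors are centred in codimension two. Thus $X$ may have transversal $A_n$-singularities along many intersecting strata.

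Our main result, Theorem~\ref{th main}, is an exact criterion. \emph{A skeletal toric variety is unobstructed if and only if, for every Gorenstein face $G$ of $P$, the lattice Minkowski summands of $G$ span the $k$-vector space $V(G)$ of its generalised Minkowski summands.} The Artinian rings need not be $k$-algebras, so deformations in mixed characteristic are included. The criterion has the following consequences.
\begin{enumerate}
\item Every affine terminal toric variety, of any dimension and index and over any field, is unobstructed. In characteristic zero, so is every skeletal variety for which the $2$-faces of $P$ are triangles or parallelograms; see Corollary~\ref{cor terminal}.
\item In characteristic zero, every skeletal variety of dimension at most four is unobstructed, with exactly one exception; see Theorem~\ref{th four}.
\item There is a skeletal Gorenstein fourfold which is obstructed precisely in characteristic two; see Example~\ref{ex char two}.
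\end{enumerate}
The criterion does not extend to all canonical toric varieties. It already fails for a polygon with one interior lattice point; see Example~\ref{ex limits}.

The proof in \cite{FZ26} lists the sums of tangent degrees which can reach an obstruction degree. We do not use the obstruction space. Instead, we attach to $P$ the Laurent polynomial with binomial coefficients along the edges, and show that under the stated condition its mutations account for all of $T^1_X$. We then integrate these mutations in a single family defined over $\ZZ$. For polygons and over $\CC$, families associated with mutations were constructed by a different method in \cite{Fil26a}.

Our construction borrows its main ideas from mirror symmetry. Defining theta functions by naive counts of non-archimedean discs, controlling these discs by the volume form, and recovering the product from a trace are ideas of Keel and Yu \cite{KY23}. Cutting out a subalgebra by means of a regular function on the mirror goes back to \cite{GHKK18}. The theorems of those papers do not cover our situation, so we give direct proofs.

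Section~\ref{sec prelim} collects preliminaries, and Section~\ref{sec family} constructs the family. In Section~\ref{sec skeletal} we study the tangent space and the Laurent polynomial of a skeletal variety. Section~\ref{sec main} proves the criterion, and Section~\ref{sec four} treats dimension four.

\section{Preliminaries}\label{sec prelim}

\subsection{The setup}

Let $k$ be any field, $N$ a lattice of rank $n$, and $M$ its dual. We write $m(a)$ for the pairing and put $N_k:=N\otimes k$. Let $\sigma\subset N_\RR$ be a nonzero strongly convex rational polyhedral cone, not necessarily of full dimension, and set
\[
S:=\sigma^\vee\cap M,\qquad X:=\Spec k[S].
\]
We assume that $X$ is $\QQ$-Gorenstein, so that some $R^*\in M_\QQ$ equals $1$ on all primitive ray generators. These generators are the vertices of the lattice polytope $P:=\sigma\cap\{R^*=1\}$. A face $G$ of $P$, possibly $P$ itself, is \emph{Gorenstein} if some element of $M$ equals $1$ on $G$. The lattice length of an edge $E$ is denoted by $\ell(E)$.

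\begin{definition}
A lattice polytope is \emph{skeletal} if each of its lattice points is a vertex or lies on an edge. The variety $X$ is \emph{skeletal} if $P$ is skeletal and all edges of $P$ are Gorenstein.
\end{definition}

If $X$ is canonical, then all edges are Gorenstein, and the crepant exceptional divisors correspond to the lattice points of $P$ other than the vertices. A point in the relative interior of a face $G$ gives a centre of codimension $\dim G+1$. If $X$ is terminal, there are no such points; see \cite[Section~11.4]{CLS11}.

A lattice polytope is skeletal exactly when no lattice point lies in the relative interior of a triangle contained in it. Hence lattice subpolytopes of skeletal polytopes are skeletal. Moreover, a segment in a skeletal polytope which has an interior lattice point is contained in an edge. By the classification of polygons without interior lattice points \cite{Rab89}, a skeletal polygon is lattice equivalent to one of
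\begin{equation}\label{eq polygons}
\begin{aligned}
2\Delta_2&:=\conv\{(0,0),(2,0),(0,2)\},\\
T_{a,b}&:=\conv\{(0,0),(a,0),(0,1),(b,1)\},\qquad a\geq b\geq0,\quad a\geq 1.
\end{aligned}
\end{equation}

\subsection{Minkowski summands}

Let $G$ be a lattice polytope. For each $2$-face $F$, orient the primitive vectors $d_E$ of its edges cyclically. We denote by $V(G)$ the space of families $(\lambda_E)$ in $k$, indexed by the edges of $G$, which satisfy the \emph{closing conditions}
\begin{equation}\label{eq closing}
\sum_{E\subset F}\lambda_Ed_E=0
\end{equation}
in $N_k$ for all $2$-faces $F$. For $2\Delta_2$ the condition says that the three values agree. For $T_{a,b}$ it says that the two legs have the same value and that
\begin{equation}\label{eq trapezoid}
\lambda_{\rm bottom}-\lambda_{\rm top}=(a-b)\lambda_{\rm leg},
\end{equation}
where $\lambda_{\rm top}=0$ if $b=0$.

If $G=Q+Q'$ for lattice polytopes $Q$ and $Q'$, we call $Q$ a \emph{lattice summand} of $G$. Each edge of $G$ determines an edge or vertex of $Q$, and their lengths form a vector $\lambda(Q)\in V(G)$. We say that $V(G)$ is \emph{spanned by lattice summands} if these vectors span it.

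We use the standard description of Minkowski summands in the following form; see \cite[(2.2)]{Alt97} and \cite[(2.6)]{Alt00}.

\begin{lemma}\label{lem summands}
Let $\Pi\subset N_\RR$ be a rational polyhedron with a vertex. For each compact edge $E$ let $\lambda_E$ be an integer with $0\leq\lambda_E\leq\ell(E)$, and suppose that \eqref{eq closing} holds in $N$ for all compact $2$-faces. Then there are points $Q(v)\in N$, indexed by the vertices of $\Pi$, whose differences along the compact edges are the vectors $\lambda_Ed_E$. Their convex hull $Q$ satisfies $v+Q-Q(v)\subset\Pi$ for all $v$. If $\Pi$ is a lattice polytope, then $Q$ is a lattice summand with $\lambda(Q)=\lambda$.
\end{lemma}

\subsection{Deformation theory}

Let $A$ be an Artinian local ring with residue field $k$. A \emph{deformation} of $X$ over $A$ is a flat $A$-algebra whose reduction is identified with $k[S]$. We call $X$ \emph{unobstructed} if every deformation lifts along every surjection of such rings. This implies the usual notion, in which only $k$-algebras are allowed.

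A deformation is a free $A$-module with a basis lifting the monomials $\chi^m$, so it is given by structure constants. Let $A'\to A$ be a small extension with kernel $J$. The structure constants of two liftings of one deformation differ by a symmetric Hochschild $2$-cocycle with values in $k[S]\otimes_kJ$. This cocycle has a class in $T^1_X\otimes_kJ$, and the liftings are isomorphic if the class is zero. The torus action gives $T^1_X=\bigoplus_{r\in M}T^1_X(-r)$.

\subsection{The tangent space}

For $r\in M$ and a vertex $v$ of $P$, put
\[
K_v^r:=\{m\in S\mid m(v)<r(v)\},\qquad K^r:=\bigcup_vK^r_v=\{m\in S\mid m-r\notin S\}.
\]
A first-order deformation of degree $-r$ is trivial on the torus. It is therefore a subalgebra of $(k[\epsilon]/\epsilon^2)[M]$ with a basis
\begin{equation}\label{eq first order}
\chi^m+\epsilon\,\psi(m)\chi^{m-r},\qquad m\in S.
\end{equation}
This identifies $T^1_X(-r)$ with the space of functions $\psi\colon K^r\to k$ such that $\psi(m+m')=\psi(m)+\psi(m')$ whenever $m,m'\in S$ and $m+m'\in K^r$, modulo restrictions of elements of $N_k$; cf.\ \cite{AS98}.

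\begin{definition}[cf.\ \cite{Fil26a}]
Let $0\neq r\in M$ and let $Q\subset r^\perp$ be a lattice polytope. We call $(r,Q)$ a \emph{deformation pair} if, for every vertex $v$ of $P$ with $r(v)>0$, there is a vertex $Q(v)$ of $Q$ such that
\begin{equation}\label{eq pair}
v+r(v)\bigl(Q-Q(v)\bigr)\subset P.
\end{equation}
\end{definition}

If $m\in K_v^r$ and $q$ is a vertex of $Q$, then \eqref{eq pair} shows that the integer $m(q-Q(v))$ is greater than $-1$. Hence $\min_Qm=m(Q(v))$ on $K_v^r$, and the function $\psi(m)=\min_Qm$ defines a class
\[
\xi(r,Q)\in T^1_X(-r).
\]
This class is additive under Minkowski sums in $Q$.

\section{Deformations over $\ZZ$ associated with mutations}\label{sec family}

Let $f=\sum c_ax^a\in\CC[N]$, let $0\neq r\in M$, and let $0\neq g\in\CC[N\cap r^\perp]$. Following \cite{ACGK12,Fil26a}, we call $f$ \emph{$(r,g)$-mutable} if $g^j$ divides $\sum_{r(a)=j}c_ax^a$ for every $j>0$. The field $\CC$ is auxiliary here and is unrelated to $k$.

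\begin{theorem}\label{th family}
Let $f\in\CC[N]$ have Newton polytope $P$ and be $(r_i,g_i)$-mutable for all $i$ in a finite set $I$. Suppose that each $g_i$ is squarefree, and let $Q_i$ be its Newton polytope. Let $B$ be the quotient of $\ZZ[t_i\mid i\in I]$ by a power of the ideal $(t_i\mid i\in I)$. Then there are elements $\vartheta_m\in B[M]$, for $m\in M$, with the following properties.
\begin{enumerate}
\item For suitable $q_i\in N$, and up to terms of order two in the $t_i$,
\[
\vartheta_m\equiv\chi^m+\sum_{i\in I}t_i\Bigl(m(q_i)-\min_{Q_i}m\Bigr)\chi^{m-r_i}.
\]
\item The free module $\mathcal A:=\bigoplus_{m\in S}B\vartheta_m$ is a subalgebra of $B[M]$.
\item The construction is compatible with lowering the order of truncation and with setting some of the $t_i$ equal to zero.
\end{enumerate}
\end{theorem}

\subsection{Discs and curves}

Fix $p\in M_\RR$ which is injective on $N$. Let $L$ be the ring of series
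\[
\sum_{a\in N_\QQ}c_ay^a,\qquad c_a\in\CC[[w]],
\]
which have only finitely many terms with $p(a)$ below any given bound. It is a domain, complete for the valuation $\val$ given by the least value of $p$ on the support. Let $L^\circ$ be the subring where $\val\geq0$.

The series with constant coefficients form a field $\Lambda\supset\CC(N)$. It is complete, with residue field $\CC$ and divisible value group, and so it is algebraically closed. Let $\fm\subset\Lambda$ be the set where $\val>0$. For $z\in\fm$, evaluation at $w=z$ is a homomorphism $L\to\Lambda$ with kernel $(w-z)$.

A \emph{configuration} is a finite set $Z\subset\Lambda$ with a label $i(z)\in I$ for each point. We write $(r_z,g_z)$ for the pair with index $i(z)$, and we put $r_Z:=\sum_zr_z$. The \emph{type} of $Z$ is the monomial $t^Z:=\prod_zt_{i(z)}$.

\begin{definition}
A \emph{disc of charge $m\in M$} consists of a configuration $Z\subset\fm\setminus\{0\}$ and an element $e$ of $H:=M\otimes L^\circ$ such that the substitution $x^a\mapsto\gamma^a$ given by
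\begin{equation}\label{eq disc}
\gamma^a:=y^a\exp(e(a))\,w^{m(a)}\prod_{z\in Z}(w-z)^{-r_z(a)}
\end{equation}
satisfies
\begin{equation}\label{eq incidence}
g_z(\gamma)|_{w=z}=0\qquad\text{for all }z\in Z.
\end{equation}
The disc is \emph{standard} if $e=0$.

Fix distinct numbers $b_1,\dots,b_s\in\CC$, where $s\geq2$. A \emph{curve of charges $m_1,\dots,m_s$} is a configuration $Z\subset\Lambda\setminus\{b_1,\dots,b_s\}$ with $r_Z=\sum_jm_j$ such that \eqref{eq incidence} holds for
\begin{equation}\label{eq curve}
\gamma^a:=y^a\prod_{j=1}^s(w-b_j)^{m_j(a)}\prod_{z\in Z}(w-z)^{-r_z(a)}.
\end{equation}
\end{definition}

Condition \eqref{eq incidence} makes sense because the exponents of $g_z$ lie in $r_z^\perp$.

\begin{lemma}\label{lem curves}
Every point of a curve lies in one of the sets $b_j+\fm$. The number of curves of given charges and type is finite and independent of $p$.
\end{lemma}

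\begin{proof}
Choose a basis $\mu_1,\dots,\mu_n$ of $M$. Let $\delta_\nu$ be the derivation of $\Lambda(w)$ which kills $w$ and multiplies each term $c_ay^a$ by $\mu_\nu(a)$, and let $\delta_0:=\partial/\partial w$. The logarithmic derivatives $a\mapsto\delta_\nu\gamma^a/\gamma^a$ are the following vectors in $M\otimes\Lambda(w)$:
\[
\omega_0=\sum_j\frac{m_j}{w-b_j}-\sum_z\frac{r_z}{w-z},\qquad
\omega_\nu=\mu_\nu+\sum_z\frac{\delta_\nu z}{w-z}\,r_z\quad(\nu\geq1).
\]

Fix $z\in Z$. For $\nu\geq1$, the vector $\omega'_\nu:=\omega_\nu+(\delta_\nu z)\omega_0$ is regular at $z$. Among the nonzero $g=\sum\alpha_ax^a\in\CC[N\cap r_z^\perp]$ with $g(\gamma)|_{w=z}=0$, choose one with the fewest terms, and put $u:=\sum\alpha_a\gamma^a(z)\,a\in N\otimes\Lambda$. Then $u\neq0$. Otherwise $\sum\alpha_a\mu(a-a_0)x^a$, for $a_0$ in the support of $g$ and general $\mu\in M$, would be a shorter choice. Applying $\delta_\nu$ to $\sum\alpha_a\gamma^a(z)=0$ shows that $\omega'_\nu(z)$ annihilates $u$. Thus
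\begin{equation}\label{eq hyperplane}
r_z,\ \omega'_1(z),\ \dots,\ \omega'_n(z)\quad\text{lie in the hyperplane }u^\perp.
\end{equation}
The pole of $\omega_0$ at $z$ is simple with residue $-r_z$. Hence all maximal minors of $(\omega_0,\omega'_1,\dots,\omega'_n)$ are regular at $z$, and so are those of $(\omega_0,\omega_1,\dots,\omega_n)$.

It follows that $\det(\omega_1,\dots,\omega_n)$ has no poles, so it equals its value $1$ at infinity. Let $D_\nu$ be the determinant obtained by replacing $\omega_\nu$ with $\omega_0$. By \eqref{eq hyperplane},
\begin{equation}\label{eq one}
0=\det(\omega'_1,\dots,\omega'_n)(z)=1+\sum_\nu(\delta_\nu z)D_\nu(z).
\end{equation}
Since $r_Z=\sum m_j$, the vector $\omega_0$ vanishes to order two at infinity. Therefore $D_\nu=A_\nu/\prod_j(w-b_j)$ for a polynomial $A_\nu$ of degree at most $s-2$. As $\delta_\nu$ does not lower valuations, the entries of $\omega_0,\dots,\omega_n$ have nonnegative Gauss valuation. So the coefficients of $A_\nu$ have nonnegative valuation.

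If $\val z<0$, then $\val\bigl((\delta_\nu z)D_\nu(z)\bigr)\geq\val z-2\val z>0$. If $\val z\geq0$ and $z$ lies in no $b_j+\fm$, then $\delta_\nu z\in\fm$ and $\val D_\nu(z)\geq0$. Both cases contradict \eqref{eq one}, which proves the first assertion.

After ordering their points, the curves of given charges and type are the $\Lambda$-points of a quasi-affine variety over $\CC(N)$ whose definition does not involve $p$. The image of each coordinate is constructible and omits infinitely many elements of $\Lambda$, so it is finite. The variety is therefore finite, and its number of points is the same over every algebraically closed extension of $\CC(N)$.
\end{proof}

\begin{lemma}\label{lem gluing}
There is a bijection between the curves $Z$ of charges $m_1,\dots,m_s$ and the tuples $(Z_1,\dots,Z_s)$ of standard discs of these charges with $\sum r_{Z_j}=\sum m_j$. It satisfies $t^Z=\prod_jt^{Z_j}$.
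\end{lemma}

\begin{proof}
We show that both sets are systems of representatives for the orbits of one group action. Call a map \emph{contracting} if it raises the valuation of differences by a fixed positive amount.

For $h\in H$, let $\tau_h$ be the continuous $\CC[[w]]$-algebra endomorphism of $L$ with $\tau_h(y^a)=y^a\exp(h(a))$. It preserves valuations, and
\begin{equation}\label{eq tau}
\tau_h\tau_{h'}=\tau_{h+\tau_hh'},\qquad
\val(\tau_hF-\tau_{h'}F)\geq\val F+\val(h-h').
\end{equation}
Let $h^0\in M\otimes\CC[[w]]$ be the coefficient of $y^0$ in $h$. Then $\tau_{-h^0}$ is invertible, and $\tau_{-h^0}\tau_h$ differs from the identity by a contracting map. Thus $\tau_h$ is an automorphism, and $H$ is a group under $h*h':=h+\tau_hh'$.

For $F\in L$ and $z\in\fm$, put $\partial_zF:=(F-F(z))/(w-z)\in L$. Both $F(z)$ and $\partial_zF$ have valuation at least $\val F$. Replacing $z$ by $z'$ changes them by terms of valuation at least $\val F+\val(z-z')$. Hence, given $z\in\fm$, the equation $z_h=(\tau_hz)(z_h)$ has a unique solution $z_h\in\fm$, and
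\[
\tau_h(w-z)=U_{z,h}\,(w-z_h),\qquad U_{z,h}:=1-\partial_{z_h}(\tau_hz).
\]
By these estimates and \eqref{eq tau}, both $z_h$ and $\log U_{z,h}$ are contracting functions of $h$, with gain $\val z$.

The automorphism $\tau_h$ fixes $w$ and carries the prime ideal $(w-z)$ onto $(w-z_h)$. It therefore takes distinct nonzero points to distinct nonzero points and preserves \eqref{eq incidence}. Applying it to \eqref{eq disc} defines an action of $H$ on the discs of charge $m$, preserving the type:
\[
Z^h:=\{z_h\mid z\in Z\},\qquad e^h:=h+\tau_he-\sum_{z\in Z}r_z\log U_{z,h}.
\]

Now fix values of the logarithms $\log(b_j-b_l)$, and put
\[
\Phi_j(Z_1,\dots,Z_s):=\sum_{l\neq j}\Bigl(m_l\log(w+b_j-b_l)-\sum_{z\in Z_l}r_z\log(w+b_j-b_l-z)\Bigr)\in H.
\]
By Lemma~\ref{lem curves}, a curve has the form $\bigcup_j(b_j+Z_j)$ with $Z_j\subset\fm\setminus\{0\}$. Expanding \eqref{eq curve} at the points $b_j$ identifies the curves with the tuples of discs $(Z_j,e_j)$ for which $\sum r_{Z_j}=\sum m_j$ and $e_j=\Phi_j(Z_1,\dots,Z_s)$ for all $j$.

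Take any tuple of discs $(Z_j,e_j)$ with $\sum r_{Z_j}=\sum m_j$. Its translate by $(h_1,\dots,h_s)\in H^s$ is a curve exactly when
\[
h_j=\Phi_j(Z_1^{h_1},\dots,Z_s^{h_s})-\tau_{h_j}e_j+\sum_{z\in Z_j}r_z\log U_{z,h_j}\qquad\text{for all }j.
\]
The right-hand side is a contracting function of $(h_1,\dots,h_s)$. For the middle term this follows from \eqref{eq tau}, because $\tau_{h_j}$ fixes the coefficient of $y^0$ in $e_j$. As $H^s$ is complete, there is a unique solution. Thus each $H^s$-orbit of such tuples contains exactly one curve. The same argument with $0$ in place of $\Phi_j$ shows that it contains exactly one tuple of standard discs.
\end{proof}

\subsection{The family}

Take $s=2$, an empty second disc and a suitable $m_2$ in the two lemmas. We see that there are finitely many standard discs of given charge and type. We may therefore define
\[
\vartheta^p_m:=\sum_Zt^Z\chi^{m-r_Z}\in B[M],
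\]
where $Z$ runs over the standard discs of charge $m$. The empty disc contributes $\chi^m$, so these elements form a basis of $B[M]$. We fix one value $p_0$ once and for all and set $\vartheta_m:=\vartheta_m^{p_0}$.

\begin{proof}[Proof of Theorem~\ref{th family}]
Property (3) is clear. For (1), write $g_i=\sum\alpha_ax^a$. The standard discs of type $t_i$ are the roots in $\fm\setminus\{0\}$ of $\sum\alpha_ay^az^{m(a)}$. This Laurent polynomial in $z$ is the image of $g_i(y)$ under an automorphism of $\CC[N][z^{\pm1}]$, so its nonzero roots are simple. Its lowest exponent is $\min_{Q_i}m$. Its unique coefficient of least valuation occurs in degree $m(q_i)$, where $q_i$ is the vertex of $Q_i$ minimising $p_0$. By the Newton polygon, it has $m(q_i)-\min_{Q_i}m$ roots in $\fm\setminus\{0\}$.

We turn to (2). Let $\CT\colon B[M]\to B$ take the coefficient of $\chi^0$. By Lemma~\ref{lem gluing}, $\CT(\vartheta^p_{m_1}\cdots\vartheta^p_{m_s})$ is the sum of $t^Z$ over the curves of charges $m_1,\dots,m_s$. By Lemma~\ref{lem curves}, it is independent of $p$. Let $\Psi_p$ be the $B$-linear automorphism of $B[M]$ with $\Psi_p(\vartheta_m)=\vartheta_m^p$. The cases $s=2$ and $s=3$ give
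\[
\CT\bigl(\Psi_p(F_1F_2)\Psi_p(F_3)\bigr)=\CT(F_1F_2F_3)=\CT\bigl(\Psi_p(F_1)\Psi_p(F_2)\Psi_p(F_3)\bigr)
\]
for all $F_1,F_2,F_3\in B[M]$. The pairing defined by $\CT$ is nondegenerate, so $\Psi_p$ is a ring automorphism.

Let $v(p)$ be the vertex of $P$ minimising $p$, and let $\mathcal O_p\subset B[M]$ be the subalgebra spanned by the $\chi^m$ with $m(v(p))\geq0$. It suffices to prove that
\begin{equation}\label{eq intersection}
\mathcal A=\bigcap_p\Psi_p^{-1}(\mathcal O_p).
\end{equation}
Let $Z$ be a standard disc of charge $m\in S$, and consider $f(\gamma)\in\Lambda(w)$. It is regular at $w=0$ because $m\geq0$ on $P$. It is regular at each $z\in Z$ as well. Indeed, the monomials with $r_z(a)=j>0$ have poles of order $j$, but their sum in $f$ is divisible by $g_z^j$, and $g_z(\gamma)$ vanishes at $z$. Thus $f(\gamma)$ is a polynomial in $w$.

Put $v=v(p)$. The polynomial $y^{-v}f(\gamma)$ has Gauss valuation zero, and its reduction is $c_vw^{(m-r_Z)(v)}$. Hence $(m-r_Z)(v)\geq0$. This shows that $\vartheta^p_m\in\mathcal O_p$ and gives one inclusion in \eqref{eq intersection}.

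If the inclusion were strict, the right-hand side would contain a nonzero element $F=\sum_{m\notin S}\beta_m\vartheta_m$. Choose a monomial $t^\kappa$ of least total degree among those occurring in the $\beta_m$, and an $m$ such that it occurs in $\beta_m$. Then $t^\kappa\chi^m$ occurs in $\Psi_p(F)$ for every $p$. Since $m\notin S$, we can choose $p$ with $m(v(p))<0$, a contradiction.
\end{proof}

\section{Skeletal toric varieties}\label{sec skeletal}

In this section $X$ is skeletal. Given $r\in M$, we call a face of $P$ \emph{positive} if $r>0$ on it, and \emph{level} if $r$ is constant on it.

\subsection{The tangent space}

Call a positive edge $E$ \emph{active} if it is level and $r(E)\leq\ell(E)$. Let $W(r)$ be the space of families $(\lambda_E)$ in $k$, indexed by the positive edges, which vanish on the inactive edges and satisfy \eqref{eq closing} on all positive $2$-faces. For Gorenstein $X$ over $\CC$, the next lemma is contained in \cite[Theorem~4.1]{Alt00}.

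\begin{lemma}\label{lem tangent}
Let $\psi$ represent a class in $T^1_X(-r)$. There are $\psi_v\in N_k$, indexed by the positive vertices, and $\lambda\in W(r)$ such that $\psi=\psi_v$ on $K_v^r$ and the differences of the $\psi_v$ along the positive edges are the vectors $\lambda_Ed_E$. The class of $\psi$ is determined by $\lambda$.
\end{lemma}

\begin{proof}
The monoid $S\cap v^\perp\subset K_v^r$ generates $M\cap v^\perp$. If $r(v)\geq2$, choose $m_1\in S$ with $m_1(v)=1$. Every $m\in K_v^r$ then satisfies $m+s=m(v)m_1+s'$ for some $s,s'\in S\cap v^\perp$. In either case, $\psi$ agrees on $K_v^r$ with some $\psi_v\in N_k$. If $r(v)=1$, we may add any multiple of $v$ to $\psi_v$.

Let $E=[v,v']$ be a positive edge, with $v'=v+\ell d$, $d$ primitive, and $r(v)\leq r(v')$. Since $E$ is Gorenstein, $v$ and $d$ are part of a basis of $N$. The difference $\psi_{v'}-\psi_v$ vanishes on $K^r_v\cap K^r_{v'}$. This set contains $S\cap E^\perp$, which generates $M\cap E^\perp$. Hence
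\[
\psi_{v'}-\psi_v=\alpha_Ev+\lambda_Ed,\qquad\alpha_E,\lambda_E\in k.
\]
There are elements $m\in S$ with $(m(v),m(v'))=(0,\ell)$ and with $(m(v),m(v'))=(1,1)$. The first gives $\lambda_E=0$ if $r(v')>\ell$. The second gives $\alpha_E=0$ if $r(v)\geq2$. If $r(v')\leq\ell$, then $E$ is active, because $\ell$ divides $r(v')-r(v)$.

In all cases we get $r(\psi_{v'})-r(\psi_v)=\alpha_E$. The vertices with $r\geq2$ span a connected subgraph of $P$, so $r(\psi_v)$ is constant on them. We adjust the remaining $\psi_v$ so that it is constant on all positive vertices. Then every $\alpha_E$ vanishes, and $\lambda\in W(r)$. The last assertion holds because the positive vertices span a connected subgraph.
\end{proof}

\begin{proposition}\label{prop spanning}
The space $T^1_X(-r)$ is spanned by classes $\xi(r,Q)$ of deformation pairs in each of the following cases:
\begin{enumerate}
\item $\max_Pr\neq1$;
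\item $\max_Pr=1$, and $V(G)$ is spanned by lattice summands for $G=P\cap\{r=1\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $\max_Pr\leq0$, then $T^1_X(-r)=0$. In case (2) we have $W(r)=V(G)$. Each lattice summand $Q$ of $G$, translated into $r^\perp$, gives a deformation pair whose edge vector is $\lambda(Q)$. So Lemma~\ref{lem tangent} applies.

Let $\max_Pr\geq2$. We examine \eqref{eq closing} on a positive $2$-face $F$, for families supported on the active edges. If $F$ is not level, it has at most two active edges, and they are parallel. If $F$ is level with $r(F)\geq2$, its active edges have length at least two. By \eqref{eq polygons}, they are parallel or are the three sides of $2\Delta_2$. In these cases the condition consists of equations $\lambda_E=\lambda_{E'}$ or $\lambda_E=0$, which are the same over $\ZZ$ and over $k$.

Suppose that $r=1$ on $F$. The tangent cone of $P$ along $F$, taken modulo the directions of $F$, has a ray on which $r$ increases. So $F$ is the face minimising $r$ of some $3$-face. The expressions \eqref{eq closing} for the facets of this $3$-face, suitably oriented, add up to zero. Hence the condition for $F$ follows from those already considered.

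Consequently $W(r)$ is spanned by vectors with entries in $\{0,1\}$ which satisfy the closing conditions in $N$. Apply Lemma~\ref{lem summands} to such a vector and to $\Pi=\sigma\cap\{r=1\}$. This is possible because the compact faces of $\Pi$ correspond to the positive faces of $P$, and an active edge $E$ becomes a parallel edge of length $\ell(E)/r(E)\geq1$. We obtain a lattice polytope $Q$, which we may take in $r^\perp\cap(R^*)^\perp$, with $v/r(v)+Q-Q(v)\subset\sigma$ for all positive $v$. Multiplying by $r(v)$ gives \eqref{eq pair}. We conclude by Lemma~\ref{lem tangent}.
\end{proof}

\subsection{The binomial Laurent polynomial}

For a skeletal polytope $Q$, define $f_Q=\sum_{a\in Q\cap N}c_ax^a$ as follows. We put $c_a=1$ at the vertices, and $c_a=\binom{\ell}{j}$ at the $j$-th lattice point of an edge of length $\ell$. This is the usual choice of edge coefficients in mirror symmetry; cf.\ \cite{ACGK12}. If $Q$ and $Q'$ are lattice polytopes and $Q+Q'$ is skeletal, then
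\begin{equation}\label{eq product}
f_{Q+Q'}=f_Qf_{Q'}.
\end{equation}
Indeed, both sides are supported on the $1$-skeleton of $Q+Q'$, and both restrict to $x^v(1+x^d)^\ell$ on an edge $[v,v+\ell d]$ with $d$ primitive.

\begin{proposition}\label{prop mutable}
For every deformation pair $(r,Q)$, the polynomial $f_P$ is $(r,f_Q)$-mutable.
\end{proposition}

Here and below we only consider pairs with $\max_Pr>0$, so that $Q$ is skeletal by \eqref{eq pair}.

\begin{proof}
We may assume that $Q$ is not a point. Fix $j\geq1$ such that $P_j:=P\cap\{r=j\}$ contains a lattice point.

We first note that every point of $P_j$ lies in a translate of $jQ$ contained in $P_j$. Write the point as a convex combination of vertices of $P$, and replace each positive vertex by the set \eqref{eq pair}. This gives a translate of $j'Q$ through the point, with $j'\geq j$, which we then shrink.

A lattice point of $P_j$ is either a vertex of $P_j$ or an interior point of a level edge of $P$. Hence the vertices of $P_j':=\conv(P_j\cap N)$ are the lattice vertices of $P_j$. A translate of $jQ$ in $P_j$ through such a point has that point as a vertex, so it is a lattice polytope and lies in $P'_j$. It follows that $jQ$ is a lattice summand of $P'_j$. By \eqref{eq product}, $f_Q^j$ divides $f_{P'_j}$.

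Let $C_j$ be the set of lattice points of $P_j$ which are interior to non-level edges of $P$. The part of $f_P$ supported on $P_j$ is
\[
f_{P'_j}+\sum_{a\in C_j}(c_a-1)x^a.
\]
Suppose that $a\in C_j$ and $j\geq2$. By the above, $P_j$ contains a segment $[a,a+jd]$ with $0\neq d\in N$. This segment has an interior lattice point, so it lies in a level edge of $P$. That is impossible, since $a$ is interior to another edge. Thus $C_j=\emptyset$ for $j\geq2$.

Now let $a\in C_1$ be interior to the edge $[u,v]$, where $v=u+\ell e$ with $e$ primitive and $r(e)>0$. Then $h:=r(a+e)\geq2$, and $C_h=\emptyset$ forces $a+e=v$. Let $q\neq Q(v)$ be a lattice point of $Q$, and put $d:=q-Q(v)$. By \eqref{eq pair} we have $v+hd\in P$, and
\[
a+d=\frac1\ell\,u+\frac1h\,(v+hd)+\Bigl(1-\frac1\ell-\frac1h\Bigr)v.
\]
This lattice point cannot be interior to a triangle, so $\ell=h=2$. Then $a+d$ is the midpoint of the non-level segment $[u,v+2d]$, and so it lies in $C_1$.

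We have shown that $c_a=2$ and that $a-Q(v)+(Q\cap N)\subset C_1$ for every $a\in C_1$. The points of $C_1$ are vertices of $P_1$. Therefore all lattice points of $Q$ are vertices, and two different translates of $Q$ in $P_1$ cannot share a point of $C_1$. So $C_1$ is a disjoint union of translates of $Q\cap N$, and $f_Q$ divides $\sum_{a\in C_1}x^a$.
\end{proof}

\section{Unobstructedness of skeletal toric varieties}\label{sec main}

\begin{theorem}\label{th main}
Let $X$ be a skeletal affine toric variety over a field $k$. The following are equivalent.
\begin{enumerate}
\item $X$ is unobstructed.
\item Deformations of $X$ lift along all surjections of Artinian local $k$-algebras with residue field $k$.
\item For every Gorenstein face $G$ of $P$, the space $V(G)$ is spanned by lattice summands.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (1) implies (2).

\smallskip
\noindent\emph{(3) implies (1).} By Proposition~\ref{prop spanning}, $T^1_X$ is spanned by the classes $\xi(r,Q)$. By Proposition~\ref{prop mutable}, $f_P$ is $(r,g)$-mutable for each irreducible factor $g$ of $f_Q$ in $\CC[N\cap r^\perp]$. The Newton polytopes of these factors, counted with multiplicity, add up to a translate of $Q$. We thus have a collection of pairs $(r_i,g_i)$, with $g_i$ squarefree, for which $f_P$ is mutable and whose classes $\xi_i:=\xi(r_i,Q_i)$ span $T^1_X$.

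Let $A$ be an Artinian local ring with residue field $k$. Let $\mathbf a=(a_i)$ be a family in its maximal ideal with almost all $a_i$ zero. Substituting $t_i=a_i$ in Theorem~\ref{th family} gives a deformation $\mathcal A(\mathbf a)$ of $X$ over $A$. We claim that every deformation has this form. As in \cite{FZ26}, we use induction on the length of $A$; the case $A=k$ is trivial.

Let $\mathcal Y$ be a deformation over $A$, and choose a small extension $A\to A/J$ with $J\neq0$. By induction, and after lifting the parameters, $\mathcal Y$ and some $\mathcal A(\mathbf a)$ lift the same deformation over $A/J$. They differ by an element of $T^1_X\otimes J$. Replace $a_i$ by $a_i+j_i$, with $j_i\in J$ almost all zero. Since the maximal ideal annihilates $J$, only the linear terms of the structure constants contribute to the change. By Theorem~\ref{th family}(1) and \eqref{eq first order}, the lifting changes by $-\sum\xi_i\otimes j_i$. As the $\xi_i$ span $T^1_X$, a suitable choice of the $j_i$ yields $\mathcal Y$. This proves the claim. The parameters $a_i$ lift along any surjection, so $X$ is unobstructed.

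\smallskip
\noindent\emph{(2) implies (3).} We recover Minkowski summands from the roots of polynomials attached to the edges, following the idea of \cite{Alt97}; see also \cite{Fil26b}.

Let $G$ be a Gorenstein face and $\lambda\in V(G)$. Choose $s\in S$ whose zero set on $P$ is $G$. Choose $r\in M$ which equals $1$ on $G$ and is nonpositive on the other vertices of $P$. By the closing conditions there are $\psi_v\in N_k$, indexed by the vertices of $G$, with differences $\lambda_Ed_E$ along the edges and with $r(\psi_v)=0$. Put
\[
\mu(m):=\min_Gm,\qquad M_v:=\{m\in M\mid m(v)=\mu(m)\}.
\]
The rule $\psi(m):=m(\psi_v)$ for $m\in M_v$ is well defined and gives a class in $T^1_X(-r)$.

Give $\epsilon$ degree $r$. Every graded deformation over $k[\epsilon]/\epsilon^j$ has a graded lifting to $k[\epsilon]/\epsilon^{j+1}$. Indeed, by (2) some lifting exists. Associativity is an inhomogeneous linear equation for the coefficient of $\epsilon^j$ in the product, and the component of degree $-jr$ of a solution is again a solution. Since $m-jr\notin S$ for $j>\mu(m)$, we obtain a graded $k[\epsilon]$-algebra, free on a basis indexed by $S$, which extends \eqref{eq first order}.

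Invert the basis element of degree $s$, and call the result $\mathcal B$. Then $\mathcal B_m=0$ if $\mu(m)<0$, and $\mathcal B/\epsilon\mathcal B$ is the algebra of the monoid $\{\mu\geq0\}$. It follows that $\mathcal B$ is a domain, and that $\chi^m$ has a unique homogeneous lift if $\mu(m)=0$. Let $u\in\mathcal B_r$ be the element which equals $\chi^r$ modulo $\epsilon^2$, and put $\theta:=\epsilon/u$. For $m\in M$, let $x_m$ be $u^{\mu(m)}$ times the lift of $\chi^{m-\mu(m)r}$. Then
\begin{equation}\label{eq graded pieces}
\mathcal B_m=\bigoplus_{0\leq j\leq\mu(m)}k\,\theta^jx_m,\qquad x_m\equiv\chi^m\bigl(1+\psi(m)\theta\bigr)\pmod{\epsilon^2}.
\end{equation}
By uniqueness of the lifts, $m\mapsto x_m$ is multiplicative on each $M_v$. It extends from there to a homomorphism $\phi_v\colon M\to\Frac(\mathcal B)^\times$.

Let $E=[v,v']$ be an edge of $G$, with $v'=v+\ell d$ and $d$ primitive. The maps $\phi_v$ and $\phi_{v'}$ agree on $M_v\cap M_{v'}$, which generates $M\cap d^\perp$. Hence there is an element $F_E$, independent of the orientation of $E$, with
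\begin{equation}\label{eq FE}
\phi_v(m)/\phi_{v'}(m)=F_E^{\,m(d)}\qquad\text{for all }m\in M.
\end{equation}
Choose $m\in M_v$ and $m'\in M_{v'}$ with $m(d)=1$, $m'(d)=-1$, $\mu(m)=\mu(m')=0$ and $m+m'\in M_v\cap M_{v'}$. Then $\mu(m+m')=\ell$ and $x_mx_{m'}=F_Ex_{m+m'}$. By \eqref{eq graded pieces}, $F_E=1-\lambda_E\theta+\cdots$ is a polynomial in $\theta$ of degree at most $\ell$. Over an algebraic closure $\bar k$, write
\[
F_E=\prod_{\alpha\in\bar k^\times}(1-\alpha\theta)^{n_{E,\alpha}}.
\]
Multiplying \eqref{eq FE} around a $2$-face shows that, for each $\alpha$, the integers $n_{E,\alpha}$ satisfy \eqref{eq closing} in $N$. Since $0\leq n_{E,\alpha}\leq\ell(E)$, they define a lattice summand $Q_\alpha$ of $G$ by Lemma~\ref{lem summands}. Comparing linear terms gives $\lambda=\sum_\alpha\alpha\,\lambda(Q_\alpha)$. So $\lambda$ lies in the span of the lattice summands over $\bar k$, and hence over $k$.
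\end{proof}

\begin{corollary}\label{cor terminal}
Let $X$ be skeletal. Suppose that every $2$-face of $P$ is a triangle or a parallelogram, and that all edge lengths of $P$ are nonzero in $k$. Then $X$ is unobstructed. In particular, every affine terminal toric variety over any field is unobstructed.
\end{corollary}

\begin{proof}
Put $\rho_E:=\lambda_E/\ell(E)$. By \eqref{eq polygons} and \eqref{eq trapezoid}, the closing conditions say that $\rho$ agrees on the three sides of each triangle and on opposite sides of each parallelogram. For every face $G$, the space $V(G)$ is therefore spanned by vectors with $\lambda_E\in\{0,\ell(E)\}$ which satisfy \eqref{eq closing} in $N$. These come from lattice summands by Lemma~\ref{lem summands}. If $X$ is terminal, all edges have length one, and the $2$-faces are $T_{1,0}$ or $T_{1,1}$.
\end{proof}

\begin{example}\label{ex limits}
Neither condition in the definition of a skeletal variety can be omitted from Theorem~\ref{th main}. The anticanonical cone over the del Pezzo surface of degree six is given by a hexagon $P$ with one interior lattice point. Three segments and two triangles span $V(P)$, yet the versal base has two components \cite{Alt97}. For the cone over the rational normal quartic, $P$ is a non-Gorenstein edge. Condition (3) holds trivially, and the versal base again has two components \cite{Pin74}.
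\end{example}

\section{Skeletal toric fourfolds}\label{sec four}

Condition (3) of Theorem~\ref{th main} can fail in dimension four. In the next two examples, we place a polytope in $\ZZ^3$ at height one in $\ZZ^4$ and consider the associated Gorenstein fourfold.

\begin{example}\label{ex exception}
Let $D:=2\Delta_2\times\{0\}$ and
\[
P_*:=\conv\bigl(D\cup\{(1,1,1),(2,1,1),(1,2,1),(0,0,-1)\}\bigr).
\]
The segments from $(0,0,-1)$ to the three top vertices pass through the relative interior of $D$. Thus $P_*$ is a frustum and a pyramid glued along $D$, and the sides of $D$ are edges. Its lattice points are its seven vertices and the midpoints of these sides, so it is skeletal.

The facets are the top triangle, three trapezoids $T_{2,1}$ and three triangles $T_{2,0}$. An element of $V(P_*)$ has one value $\alpha$ on the top triangle, one value $\beta$ on the legs of the trapezoids, and one value $\gamma$ on the edges through $(0,0,-1)$. By \eqref{eq trapezoid}, its value on the sides of $D$ is
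\[
\alpha+\beta=2\gamma,
\]
and this equality is the only constraint. Hence $\dim V(P_*)=2$. A lattice summand satisfies the same equation with integers $\alpha,\beta,\gamma\in\{0,1\}$, so it is a point or a translate of $P_*$. The fourfold $X_*$ defined by $P_*$ is therefore obstructed over every field.
\end{example}

\begin{example}\label{ex char two}
The bipyramid $P=\conv(D\cup\{(1,1,1),(0,0,-1)\})$ has six facets $T_{2,0}$ and no nontrivial lattice summand. Its fourfold is unobstructed in characteristic different from two, by Corollary~\ref{cor terminal}. In characteristic two, \eqref{eq trapezoid} forces $\lambda=0$ on the sides of $D$ and leaves the values on the upper and lower edges independent. So $\dim V(P)=2$, and the fourfold is obstructed.
\end{example}

\begin{theorem}\label{th four}
Let $k$ have characteristic zero. Then $X_*$ is the only obstructed skeletal affine toric variety of dimension at most four.
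\end{theorem}

\begin{proof}
By Theorem~\ref{th main}, it suffices to show that $V(P)$ is spanned by lattice summands for every skeletal polytope $P$ of dimension at most three which is not lattice equivalent to $P_*$. In dimension at most two this follows from \eqref{eq polygons} and \eqref{eq trapezoid}. So let $P\subset\RR^3$ be three-dimensional. By the proof of Corollary~\ref{cor terminal}, we may assume that it has a facet $F\cong T_{a,b}$ with $a>b\geq1$.

We repeatedly use that a closed interval of length at least $1-1/h$ with endpoints in $\frac1h\ZZ$ contains an integer. Its first application adapts an argument of \cite{FZ26}.

\smallskip
\noindent\emph{Step 1.} Let $D\subset P$ be a lattice polygon containing a unit square, and let $w\in P$ be a lattice point at lattice distance $h\geq2$ from its plane. The section of the pyramid $\conv(D,w)$ at height one contains a square of side $1-1/h$ with vertices in $\frac1h\ZZ^3$, and hence a lattice point. That point lies on an edge of the pyramid. Therefore
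\begin{equation}\label{eq apex}
w=v+he\qquad\text{for a vertex }v\text{ of }D\text{ and some }e\in\ZZ^3.
\end{equation}
If $v$ lies on a side of $D$ of length at least two, then by \eqref{eq polygons} this side and $w$ span a copy of $2\Delta_2$, and $h=2$.

\smallskip
\noindent\emph{Step 2.} Suppose that $P$ contains a lattice triangle $D\cong2\Delta_2$ which is not a facet. The sides of $D$ lie in edges of $P$. Hence $D$ is the intersection of $P$ with a plane, its sides are edges, and $P$ has vertices on both sides of the plane. Every segment of $P$ crossing the plane does so in the relative interior of $D$.

Let $L_h$ be the set of lattice points of $P$ at height $h$ over $D$. By Step~1, $L_h$ is empty for $|h|>2$. Also, a point of $L_{\pm2}$ gives three points of $L_{\pm1}$, namely its midpoints with the vertices of $D$. In particular, $L_1$ and $L_{-1}$ are nonempty. Their sum lies in the set of interior lattice points of $2D$, which consists of three non-collinear points. So one of them, say $L_{-1}$, is a single point. It follows that $L_{-2}=\emptyset$, $|L_1|\leq3$ and $|L_2|\leq1$.

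If $L_2=\emptyset$ and $|L_1|=3$, then $P\cong P_*$. Otherwise $P$ is a bipyramid over $D$, or the convex hull of $D$, a point below it and a segment above it. In both cases at most one facet is not a triangle. The triangles then force all ratios $\lambda_E/\ell(E)$ to agree, so $V(P)$ is spanned by $\lambda(P)$.

\smallskip
\noindent\emph{Step 3.} Suppose now that every copy of $2\Delta_2$ in $P$ is a facet. We show that $P$ has lattice width one.

Assume first that there is such a facet $D$. By Step~1, a lattice point at height at least two over $D$ spans with $D$ a tetrahedron bounded by four copies of $2\Delta_2$. These are facets of $P$, so $P$ is this tetrahedron, contrary to the existence of $F$. Thus $P$ has height one over $D$.

Assume next that $P$ contains no copy of $2\Delta_2$. Choose coordinates $(x,y,z)$ with $F=T_{a,b}\times\{0\}$ and $z\geq0$ on $P$. We may suppose that $z\geq2$ somewhere on $P$. By Step~1, every lattice point with $z\geq2$ has the form \eqref{eq apex} with $v$ on the side $y=1$ of $F$. Let $L$ be the image of $P\cap\ZZ^3$ in the $(y,z)$-plane. After a shear, $(1,2)\in L$.

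Let $c\in L$ be linearly independent of $(1,2)$. We claim that no point of $\ZZ^2$ is a convex combination
\[
\mu_0(0,0)+\mu_1(1,2)+\mu_2c\qquad\text{with }\mu_i\in\tfrac1h\ZZ_{>0}\text{ and }2\mu_0\geq1-\tfrac1h,
\]
for any positive integer $h$. To see this, lift $(1,2)$ and $c$ to lattice points of $P$, and lift $(0,0)$ to the segment from $(0,0,0)$ to $(2,0,0)$. The same combination of these lifts would contain a lattice point, and that point would be interior to a triangle in $P$.

If $c=(y,1)\in L$ with $y\notin\{0,1\}$, the claim is contradicted by $h=|2y-1|$ and the weights $\bigl(\frac{h-1}{2h},\frac{h-1}{2h},\frac1h\bigr)$. So the points of $L$ at height one have $y\in\{0,1\}$, and by \eqref{eq apex} the higher points have the form $(1,z)$ or $(1-z,z)$. A point of the second kind would give $c=(-1,2)\in L$, and the weights $\bigl(\frac12,\frac14,\frac14\bigr)$ contradict the claim. Hence $0\leq y\leq1$ on $P$.

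\smallskip
\noindent\emph{Step 4.} Finally, let $P=\conv(P_0\times\{0\},P_1\times\{1\})$ have width one, and let $\lambda\in V(P)$. The closing conditions on the lateral facets show that $\lambda$ is constant on the edges joining $P_0$ to $P_1$. After subtracting a multiple of $\lambda(P)$, it vanishes there. The same conditions then identify $\lambda$ with a linear relation $\sum\lambda_\nu\nu=0$ on the set $\mathcal N$ of primitive outer edge normals common to $P_0$ and $P_1$. Here a segment has two opposite normals, and a point has none.

By \eqref{eq polygons}, a pair of opposite vectors in $\mathcal N$ gives a primitive segment which is a lattice summand of both $P_0$ and $P_1$. Likewise, a triple in $\mathcal N$ which positively spans the plane gives a common triangular lattice summand. A common lattice summand of $P_0$ and $P_1$ is a lattice summand of $P$.

Again by \eqref{eq polygons}, such pairs and triples generate all relations on $\mathcal N$, unless $\mathcal N$ consists of exactly three vectors in an open half-plane. In that case both $P_0$ and $P_1$ would be trapezoids, and these vectors would be the normals of their legs and shorter parallel sides. The negative of the middle vector would then lie in $\mathcal N$ as well, a contradiction. Hence $V(P)$ is spanned by lattice summands.
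\end{proof}

\begin{thebibliography}{GHKK18}

\bibitem[ACGK12]{ACGK12} M.~Akhtar, T.~Coates, S.~Galkin and A.~Kasprzyk, \emph{Minkowski polynomials and mutations}, SIGMA \textbf{8} (2012), Paper 094.

\bibitem[Alt97]{Alt97} K.~Altmann, \emph{The versal deformation of an isolated toric Gorenstein singularity}, Invent. Math. \textbf{128} (1997), 443--479.

\bibitem[Alt00]{Alt00} K.~Altmann, \emph{One parameter families containing three-dimensional toric Gorenstein singularities}, in: Explicit birational geometry of 3-folds, London Math. Soc. Lecture Note Ser. \textbf{281}, 2000, 21--50.

\bibitem[AS98]{AS98} K.~Altmann and A.~B.~Sletsj{\o}e, \emph{Andr\'e--Quillen cohomology of monoid algebras}, J. Algebra \textbf{210} (1998), 708--718.

\bibitem[AvS00]{AvS00} K.~Altmann and D.~van Straten, \emph{The polyhedral Hodge number $h^{2,1}$ and vanishing of obstructions}, Tohoku Math. J. \textbf{52} (2000), 579--602.

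\bibitem[CLS11]{CLS11} D.~Cox, J.~Little and H.~Schenck, \emph{Toric varieties}, Grad. Stud. Math. \textbf{124}, Amer. Math. Soc., 2011.

\bibitem[Fil26a]{Fil26a} M.~Filip, \emph{Laurent polynomials and deformations of non-isolated Gorenstein toric singularities}, arXiv:2504.04486.

\bibitem[Fil26b]{Fil26b} M.~Filip, \emph{Minkowski decompositions and universal equivariant deformations of toric pairs}, arXiv:2610.10230.

\bibitem[FZ26]{FZ26} M.~Filip and A.~Zalar, \emph{Unobstructedness of affine terminal Gorenstein toric fourfolds}, arXiv:2608.24424.

\bibitem[GHKK18]{GHKK18} M.~Gross, P.~Hacking, S.~Keel and M.~Kontsevich, \emph{Canonical bases for cluster algebras}, J. Amer. Math. Soc. \textbf{31} (2018), 497--608.

\bibitem[KY23]{KY23} S.~Keel and T.~Y.~Yu, \emph{The Frobenius structure theorem for affine log Calabi--Yau varieties containing a torus}, Ann. of Math. \textbf{198} (2023), 419--536.

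\bibitem[Pin74]{Pin74} H.~Pinkham, \emph{Deformations of algebraic varieties with $G_m$ action}, Ast\'erisque \textbf{20} (1974).

\bibitem[Rab89]{Rab89} S.~Rabinowitz, \emph{A census of convex lattice polygons with at most one interior lattice point}, Ars Combin. \textbf{28} (1989), 83--96.

\end{thebibliography}

\end{document}
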